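\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{say}[teo]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Ag}{\mathsf{A}_g}
\newcommand{\Mg}{\mathsf{M}_g}
\newcommand{\Tg}{\mathsf{T}_g}
\newcommand{\Hyp}{\mathsf{Hyp}_g}
\newcommand{\Tor}{\mathsf{Tor}_g}
\newcommand{\Hg}{\mathfrak{H}_g}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liep}{\mathfrak{p}}
\newcommand{\lies}{\mathfrak{s}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
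\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\der}{\mathrm{der}}

\begin{document}

\title{Simple Jacobians and Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35; 14H40; 14K22; 14D07}

\begin{abstract}
We prove Coleman's conjecture for simple Jacobians in every genus
$g\geq 5$ that is not divisible by $4$, $6$, $9$ or $10$: only finitely
many curves of genus $g$ have a simple Jacobian with complex
multiplication. This includes the genera $5$ and $7$, where the
conjecture fails without simplicity. The result follows from a theorem
on Hodge loci: in these genera a Hodge locus of positive dimension
contained in the Torelli locus contains no simple abelian variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is Coleman's conjecture in small genus.

\medskip

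Coleman \cite{coleman} conjectured that for $g\geq 4$ only finitely many
smooth complex curves of genus $g$ have a Jacobian with complex
multiplication (CM). There are counterexamples for every $g\leq 7$, and
the statement is now expected for $g\geq 8$, see
\cite{dejong-noot,moonen-oort,moonen}.

Call $g$ \emph{admissible} if $g\geq 5$ and $g$ is not divisible by $4$,
$6$, $9$ or $10$. The admissible integers
\[
5,\ 7,\ 11,\ 13,\ 14,\ 15,\ 17,\ 19,\ 21,\ 22,\ 23,\ 25,\ 26,\ \dots
\]
have density $26/45$ and include all the primes from $5$ on. The main
result is the following.

\begin{teo}[See Theorem \ref{coleman}]\label{main1}
If $g$ is admissible, there are only finitely many smooth complex curves
of genus $g$ whose Jacobian is simple and has complex multiplication.
\end{teo}

In particular only finitely many CM fields of degree $2g$ occur as the
endomorphism algebra of a Jacobian of dimension $g$.

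Let $\Tg\subset\Ag$ be the closure of the locus of Jacobians. By the
Andr\'e--Oort conjecture, proved for $\Ag$ by Tsimerman \cite{tsimerman},
Theorem \ref{main1} reduces to a statement on Hodge loci.

\begin{teo}[See Theorem \ref{locus}]\label{main2}
If $g$ is admissible, a Hodge locus of $\Ag$ that has positive dimension
and is contained in $\Tg$ contains no simple abelian variety.
\end{teo}

Some condition on $g$ is necessary, since Theorem \ref{main2} is false
for $g=4$ and $g=6$, see Remark \ref{sharp}. We do not obtain the full
conjecture for $g\geq 8$: we prove nothing about non-simple Jacobians or
about the remaining genera.

\medskip

Frediani, Ghigi and Pirola \cite{fgp} showed that proper Hodge loci of
$\Mg$ have codimension at least two for $g\geq3$, and related Hodge loci
to the flat summand of the Fujita decomposition. Hain \cite{hain} and
de Jong and Zhang \cite{dejong-zhang} excluded from $\Tg$ many Hodge loci
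of higher rank, among them Hilbert modular varieties for $g\geq5$. Chai
and Oort \cite{chai-oort} deduced from this and from the Andr\'e--Oort
conjecture the finiteness of CM Jacobians whose CM field has the largest
possible Galois group. Hyperelliptic curves of genus at least $8$ are
treated in \cite{lu-zuo,moonen}, and certain unitary and orthogonal
Shimura varieties in \cite{clz}. In a recent preprint J.~Chen \cite{chen}
obtains the full conjecture for $g\geq 1000$. So our theorems are new for
$g<1000$. Their proofs do not rely on that preprint.

\medskip

As in \cite{hain} and \cite{chen}, the difficulty is that the period map
ramifies along the hyperelliptic locus, so a Hodge locus in $\Tg$ need
not carry a family of curves. Section \ref{sec:simple} describes the
Hodge loci through a simple abelian variety. In Section \ref{sec:hyper}
we show that those of dimension at least two have no hyperelliptic
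divisor. This is the central step. It applies also to ball quotients,
which escape Hain's method. The tools are the flat summand of the Fujita
decomposition and a property of Hankel forms.

Section \ref{sec:lift} deals with loci that do carry a family of curves.
Theorem \ref{four} there is due to Chen. We prove the case that we need,
following his strategy. The main theorems are proved in Section
\ref{sec:proof}.

\section{Preliminaries and notation}

\begin{say}\label{hodge}
Let $H=\QQ^{2g}$ with the standard symplectic form, let $\Hg$ be the
Siegel space of Hodge structures of weight one on $H$ polarized by this
form, and let $\pi:\Hg\to\Ag$ be the projection. A \emph{Hodge locus}, or
special subvariety, is a set $\pi(D)$ with $D=G(\R)^+\cdot x$, where $G$
is the Mumford--Tate group of a point $x\in\Hg$. We call $D$ a
\emph{special domain}. We use the following standard facts, see
\cite{moonen-oort,moonen}.
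\begin{enumerate}
\item The components of an intersection of Hodge loci are Hodge loci. The
decomposable principally polarized abelian varieties form a finite union
of Hodge loci.
\item If $D'\subset D$ is special and $\gamma\in G(\QQ)^+$, then
$\gamma D'$ is special. Since $G(\QQ)^+$ is dense in $G(\R)^+$, every
non-empty open subset of $D$ meets one of these \emph{Hecke translates}.
\item CM points are dense in $D$. If $y\in D$ is a CM point and $G_1$ is
a $\QQ$-simple factor of $G^\der$, then $G_1(\R)^+\cdot y$ is a special
domain of positive dimension with derived group $G_1$.
\end{enumerate}
\end{say}

\begin{say}\label{satake}
By Satake's classification \cite{satake}, \cite[1.3 and
2.3.7]{deligne-shimura}, at most one noncompact simple factor of
$\operatorname{Lie}G^\der_\R$ acts non-trivially on a given irreducible
summand of $H_\C$. The possible factors, and the non-trivial
representations through which they act, are:
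\begin{itemize}
\item $\su(p,q)$, $1\leq p\leq q$, $p+q=n\geq3$, with $\C^n$ or its dual,
or with any $\Lambda^k\C^n$ if $p=1$;
\item $\mathfrak{sp}(2n,\R)$, $n\geq1$, with $\C^{2n}$;
\item $\so^*(2n)$, $n\geq5$, with $\C^{2n}$;
\item $\so(2,n)$, $n\geq5$, with a spin or half-spin representation.
\end{itemize}
\end{say}

\begin{say}\label{tangent}
Fix $x\in D$ and set $V=H^{1,0}_x$. Then $\liep:=T_xD$ is a space of
symmetric bilinear forms on $V$. The rank of $X\in\liep$ equals the rank
of the corresponding nilpotent endomorphism of $H_\C$. In a unitary basis
of $V$, the bounded realization of $\Hg$ centred at $x$ is the set of
symmetric matrices of operator norm less than one, and $D$ is its
intersection with $\liep$.

Being a Lie triple system, $\liep$ contains with $X$ all the matrices
$X(\bar XX)^k$. In a suitable unitary basis $X$ is diagonal with
non-negative entries. So $\liep$ also contains the matrix
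$X_0=\operatorname{diag}(1,\dots,1,0,\dots,0)$ of the same rank $r$ as
$X$. We call $\{zX_0:|z|<1\}\subset D$ a \emph{disc of rank $r$}. In
particular a special domain of dimension one is such a disc.
\end{say}

\begin{say}\label{bo}
We need two results of Berndt and Olmos \cite{berndt-olmos} on an
irreducible symmetric space of noncompact type. The real codimension of a
proper totally geodesic submanifold is at least the rank of the space. If
the space is Hermitian and has such a submanifold of real codimension at
most two, then it is a ball or the space of $\so(2,n)$ with $n\geq3$.
\end{say}

\begin{say}\label{torelli}
Let $\Tor$ be the Torelli space of smooth curves of genus $g\geq3$ with a
symplectic basis of the homology. The period map is a finite map from
$\Tor$ onto the set of indecomposable points of $\pi^{-1}(\Tg)$. Its
fibres are the orbits of the involution that changes the sign of the
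basis. Off the hyperelliptic locus this involution is free and the period
map is an immersion \cite{oort-steenbrink}. There the image of the
differential at a curve $C$ is the annihilator of the space
$I_2\subset\Sym^2H^0(K_C)$ of quadrics containing the canonical curve.

We denote by $\Hyp\subset\Ag$ the constructible set of products of one or
more Jacobians of hyperelliptic curves. Curves of genus one count as
hyperelliptic.
\end{say}

\begin{say}\label{fujita}
For a family of smooth curves over a quasi-projective curve, the
\emph{flat summand} of the Fujita decomposition is the local system of
the flat sections of the cohomology that are everywhere of type $(1,0)$.
Chen, Lu and Zuo \cite{clz} proved that its rank is at most $(5g+1)/6$ if
the family is not isotrivial. Along a disc of rank $r$ the kernel of
$X_0$ stays of type $(1,0)$. So if a Hodge locus of dimension one and
rank $r$ lies in $\Tg$ and contains the Jacobian of a smooth curve, then
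\begin{equation}\label{xiao}
g\leq 6r+1 .
\end{equation}
\end{say}

\section{Hodge loci through a simple abelian variety}\label{sec:simple}

\begin{say}\label{setting}
Let $g$ be admissible and let $S_0\subset\Tg$ be a Hodge locus of
positive dimension containing a simple abelian variety. Its group $G_0$
acts irreducibly on $H$, so the very general point of $S_0$ is simple.
Choose a $\QQ$-simple factor of $G_0^\der$, with Lie algebra $\lieg$, and
an indecomposable CM point of the domain of $S_0$. Let $D$ be the orbit
given by \ref{hodge}(3) and set $S=\pi(D)\subset S_0$.

We have $\lieg_\R=\lieg_1\oplus\dots\oplus\lieg_d$, where the $\lieg_i$
are absolutely simple and their complexifications are permuted
transitively by $\operatorname{Aut}(\C)$. The isotypic components of the
$\lieg$-module $H$ are $G_0$-stable, so there is only one. Hence the
irreducible $\lieg_\C$-modules occurring in $H_\C$, which we call
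\emph{constituents}, are conjugate under $\operatorname{Aut}(\C)$. They
have the same dimension $N$ and the same multiplicity $m$, and each is a
tensor product of non-trivial representations of the same number
$t\geq1$ of factors $\lieg_i$. Any factor is conjugate to a noncompact
one, so all these representations appear in \ref{satake}.

Let $U\subset H_\C$ be the subspace on which the noncompact $\lieg_i$ act
trivially. Then $U=U^{1,0}\oplus \overline{U^{1,0}}$, with $U^{1,0}$
independent of the point of $D$. If $U\neq0$ its conjugates span $H_\C$,
so $U$ lies in no proper subspace defined over $\QQ$. If $t=1$, then
$U=0$ exactly when all the $\lieg_i$ are noncompact.
\end{say}

\begin{lemma}\label{types}
In the setting of \ref{setting} one of the following holds.
\begin{itemize}
\item[(A)] The factors are forms of $\mathfrak{sl}_n$, with $n\geq5$, or
with $n=3$ and $t=1$.
\item[(C)] The factors are forms of $\mathfrak{sp}_{2n}$, $n\geq1$, and
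$t=1$. If one of them is compact, $m$ is even.
\item[(D)] The noncompact factors are isomorphic to $\so^*(2n)$,
$n\geq5$.
\end{itemize}
Moreover $g=ndm$ in type \emph{(C)}, and also in type \emph{(A)} when
$N=n$.
\end{lemma}

\begin{proof}
Clearly $N$ divides $2g$. As $H$ is symplectic, constituents that are not
self-dual occur in dual pairs and orthogonal ones have even multiplicity.
So $N$ divides $g$ unless the constituents are symplectic.

A factor $\so(2,n)$ with $n\geq5$ would give $8\mid N$, hence $4\mid g$.
For $\mathfrak{sl}_4$ the constituents are not symplectic and $N$ is
divisible by $4$ or by $6$. For $\mathfrak{sl}_3$ we have $N=3^t$, so
$t=1$. For $\mathfrak{sp}_{2n}$ we have $N=(2n)^t$, and the constituents
are orthogonal if $t=2$. Thus $t\geq2$ would give $4\mid g$.

The standard representation of the compact form of $\mathfrak{sp}_{2n}$
is quaternionic, so it has even multiplicity in the complexification of a
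real representation. Finally, there are $d$ constituents of dimension
$2n$ in type (C), and $2d$ of dimension $n$ in type (A) with $N=n$.
\end{proof}

\begin{lemma}\label{rigid}
If $U=0$, then $S=S_0$ and $m$ divides $N$. In type \emph{(C)} we also
have $m\leq2$.
\end{lemma}

\begin{proof}
Another $\QQ$-simple factor of $G_0^\der$ would have a noncompact real
factor. By \ref{satake} a summand of $H_\C$ on which this acts
non-trivially would lie in $U$. So $S=S_0$.

The algebra $E=\End_\lieg(H)$ is a Hodge substructure of $\End(H)$. The
image of an element of $E_\C$ of type $(-1,1)$ is a $\lieg_\C$-submodule
contained in $H^{0,1}$. The elements of $\lieg_\C$ of types $(1,-1)$ and
$(-1,1)$ act trivially on such a submodule, and they generate the
noncompact factors. So the image lies in $U=0$. Hence $E$ has type
$(0,0)$ and is the endomorphism algebra of the very general point of $S$.
It is therefore a division algebra.

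Over the centre of $E$ the dimensions of $E$ and $H$ are $m^2$ and $Nm$,
so $m\mid N$. In type (C) the isotypic components of $H_\C$ are real, so
the centre is totally real and $m\leq2$ by Albert's classification.
\end{proof}

\begin{lemma}\label{codim}
In the setting of \ref{setting} the following hold.
\begin{enumerate}
\item If $\dim D\geq2$ and $D$ contains a special domain of codimension
one, then $D$ is a ball.
\item If $U=0$ and the type is \emph{(C)}, or \emph{(A)} with $n=3$, then
all proper special subdomains and all rational boundary components of $D$
have codimension at least $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D'\subsetneq D$ be special and let $\lieg'\subsetneq\lieg$ be the
Lie algebra of its derived group. Since $\lieg'$ is defined over $\QQ$,
there are two cases.

(i) No projection $\lieg'_\R\to\lieg_i$ is onto. Then $D'$ projects to a
proper totally geodesic submanifold of each irreducible factor of $D$.

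(ii) All the projections are onto. Then each simple ideal of $\lieg'_\R$
is embedded diagonally in a set of factors $\lieg_i$. These sets form a
partition invariant under $\operatorname{Aut}(\C)$, so they have the same
cardinality $e\geq2$. Thus $e\mid d$ and $\dim D'=\dim D/e$.

\smallskip
(1) In case (i) $D$ is irreducible. If it is not a ball, \ref{bo} and
Lemma \ref{types} leave only $\so(2,3)=\mathfrak{sp}(4,\R)$. In case (ii)
$e=2$, the domain $D$ is a product of two discs and $d$ is even. So if
$D$ is not a ball, the type is (C) and $nd$ is even. If there is a
compact factor, $m$ is even and $4\mid g$. Otherwise $nd=2$ and $U=0$, so
$g\leq4$ by Lemma \ref{rigid}. Both are excluded.

(2) Here all the factors are noncompact and $g=ndm$ with $m\leq3$. An
admissible integer has a prime factor $\geq5$. So either $d\geq5$, or the
type is (C) and $n\geq5$. In case (i) the codimension of $D'$ is at least
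$d$, and in type (C) it is at least $n/2$ by \ref{bo}. In case (ii) it is
at least $\dim D/2\geq5/2$.

A rational boundary component is a product of proper boundary components
of all the factors. Its codimension is at least $nd$ in type (C) and is
$2d$ in type (A).
\end{proof}

\section{Fujita decomposition and hyperelliptic curves}\label{sec:hyper}

The first lemma is a form of a result of Lu and Zuo \cite{lu-zuo}. We
include a proof.

\begin{lemma}\label{flat}
Consider a family of smooth hyperelliptic curves over a smooth
quasi-projective curve $B$. Every disc in $B$ contains a smaller disc over
which the flat summand lies in the complexification of a constant
rational subvariation of Hodge structure.
\end{lemma}

\begin{proof}
If the flat summand has rank one, its monodromy is finite by
\cite[4.2.8]{deligne-hodge}. The theorem of the fixed part, applied on a
finite cover of $B$, gives the result. This is the argument used in
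\cite[\S3]{fgp}.

Assume that the rank is at least two. Let $Y$ be the total space over a
disc with coordinate $z$. Integrate a section of the flat summand along
the fibres, starting from a Weierstrass section. The periods are
constant, so the differential of the result is a closed holomorphic
$1$-form on $Y$. It is anti-invariant under the hyperelliptic involution.

Let $\eta,\eta'$ be two such forms, independent on the fibres. Then
$\eta\wedge\eta'=dz\wedge\psi$, where $\psi$ is an invariant holomorphic
form on the fibres. So $\psi=0$ and $\eta'=h\eta$ for a meromorphic
function $h$, which is not constant on any fibre. Since the forms are
closed, $\eta=\varphi\,dh$ with $\varphi$ meromorphic and
$d\varphi\wedge dh=0$.

Near a general point of $Y$ the function $\varphi$ is thus a function of
$h$. Therefore, over a smaller disc, $(h,\varphi)$ is holomorphic and
maps all the fibres onto one curve in $\PP^1\times\PP^1$. Let $C_0$ be
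its normalization. The form $\eta$ is the pull-back of a form on $C_0$,
which must be holomorphic. So its class lies in the complexification of
the constant subvariation $H^1(C_0,\QQ)$. Now let $\eta$ run through a
basis and add up the subvariations obtained.
\end{proof}

\begin{say}
If $C$ is hyperelliptic of genus $h$, then $H^0(K_C)$ is the space
$R_{h-1}$ of binary forms of degree $h-1$, compatibly with
multiplication. A \emph{Hankel form} on it is a bilinear form
$(a,b)\mapsto\ell(ab)$ with $\ell\in R_{2h-2}^*$. The derivative of the
period map along any deformation of $C$ is a Hankel form.
\end{say}

\begin{lemma}\label{hankel}
Let $C$ be hyperelliptic of genus $h$. Consider a totally geodesic
complex $2$-ball in $\mathfrak H_h$ through a period point of $C$, with
Lie algebra $\lies\cong\su(1,2)$. If $\lies$ annihilates a non-zero
vector of $H^1(C,\C)$, then some tangent vector to the ball at this point
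is not a Hankel form.
\end{lemma}

\begin{proof}
The vectors annihilated by $\lies$ form a real Hodge substructure. So
there is a non-zero $a\in R_{h-1}$ in the kernel of all the tangent
vectors.

Let $X\neq0$ be a tangent vector that is a Hankel form, given by $\ell$.
By Sylvester's theorem \cite[Thm.~1.44]{iarrobino-kanev} the apolar ideal
of $\ell$ is generated by two forms whose degrees add up to $2h$. The
kernel of $X$ is the part of degree $h-1$ of this ideal. So it consists
of the multiples of a single form, which divides $a$. Hence there are
only finitely many possibilities for $\ker X$.

On the other hand, by \ref{satake}, $H^1(C,\C)$ contains the standard
representation of $\lies$ and its dual. One of them has Hodge numbers
$h^{1,0}=2$, $h^{0,1}=1$. The tangent vectors induce all the linear maps
between these two pieces. So infinitely many kernels occur.
\end{proof}

\begin{teo}\label{nodivisor}
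In the setting of \ref{setting}, if $\dim S\geq2$, then $S\cap\Hyp$ has
codimension at least two in $S$.
\end{teo}

\begin{proof}
Suppose that $Z\subset S\cap\Hyp$ is irreducible, locally closed and of
codimension at most one in $S$. After shrinking $Z$ and passing to a
finite \'etale cover, there are families of smooth hyperelliptic curves
$C_j$ over $Z$ with $H=\bigoplus_jH^1(C_j,\QQ)$ as variations of Hodge
structure. Locally we regard $Z$ as a submanifold of $D$. Its tangent
vectors are direct sums of Hankel forms on the spaces $H^0(K_{C_j})$.

\smallskip
\noindent\emph{Case 1: $U\neq0$.} Restrict to an algebraic curve in $Z$.
The projection of $U^{1,0}$ to $H^1(C_j,\C)$ lies in the flat summand of
$C_j$. By Lemma \ref{flat}, over some disc $U$ lies in the
complexification of a constant rational subvariation. By \ref{setting}
this subvariation is $H$ itself. This is absurd, since the curve is not
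contracted in $\Ag$.

\smallskip
\noindent\emph{Case 2: $U=0$ and the type is \textup{(C)}, or
\textup{(A)} with $n=3$.} We argue as in \cite{hain}. Let $\bar Z$ be the
closure of $Z$ in the Satake compactification of $\Ag$. By Lemma
\ref{codim}(2) the boundary points and the decomposable points have
codimension at least two in $\bar Z$. The other points are Jacobians of
smooth hyperelliptic curves. Cutting $\bar Z$ with general hyperplanes we
get a complete curve in the moduli space of smooth hyperelliptic curves.
This is impossible, since that space is affine.

\smallskip
\noindent\emph{Case 3: the type is \textup{(A)} with $n\geq5$, or
\textup{(D)}.} Note first that for $l\geq5$ every exterior power of
$\C^l=\C^3\oplus\C^{l-3}$ contains a non-zero
$\mathfrak{sl}_3$-invariant. Indeed $\Lambda^k\C^l$ contains
$\Lambda^k\C^{l-3}$ if $k\leq l-3$, and
$\Lambda^3\C^3\otimes\Lambda^{k-3}\C^{l-3}$ if $k\geq3$. The same holds
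for $l=4$ and $k\neq2$.

Suppose that there is only one curve $C_j$. A noncompact factor of
$\lieg_\R$ is $\su(p,q)$ with $q\geq3$, or
$\so^*(2n)\supset\su(1,n-1)$. Its standard subalgebra $\su(1,3)$ gives a
totally geodesic $3$-ball through any given point of $Z$. The tangent
spaces of this ball and of $Z$ have a plane in common. The plane is
tangent to a $2$-ball, whose Lie algebra is conjugate to the standard
$\su(1,2)$. This algebra has non-zero invariants in $H_\C$, by
\ref{satake} and the observation above. This contradicts Lemma
\ref{hankel}.

Suppose that there are several curves $C_j$. Since $S$ has an
indecomposable point, $Z$ is open in a divisorial component of the
decomposable locus of $S$, which is a Hodge locus. By Lemma
\ref{codim}(1), $D$ is the ball of $\su(1,n-1)$. So $Z$ is locally a ball
with Lie algebra $\su(1,n-2)$. This algebra preserves every
$H^1(C_j,\C)$ and acts non-trivially on one of them. That space contains
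a summand $\Lambda^k\C^{n-1}$ with $1\leq k\leq n-2$.

The case $n=5$, $k=2$ does not occur. It would require $\Lambda^2\C^5$ or
$\Lambda^3\C^5$ to be a tensor factor of a constituent. That constituent
is not self-dual, so we would have $10\mid N$ and $N\mid g$. Hence
$\su(1,2)\subset\su(1,n-2)$ acts on $H^1(C_j,\C)$ non-trivially and with
non-zero invariants. Again this contradicts Lemma \ref{hankel}.
\end{proof}

\section{Hodge loci that carry a family of curves}\label{sec:lift}

In this section $g\geq3$ is arbitrary and $D$ is any special domain with
$\pi(D)\subset\Tg$. Let $D^\circ\subset D$ be the set of indecomposable
points, and let $D^*\subset D^\circ$ be the set of non-hyperelliptic
ones. Their complements are closed analytic subsets.

\begin{defin}
The domain $D$ is \emph{liftable} if $D^*\neq\emptyset$ and the inclusion
$D^\circ\subset\Hg$ lifts to a holomorphic map $D^\circ\to\Tor$.
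\end{defin}

If $D$ is liftable, then by \ref{hodge}(2) every special subdomain of $D$
has a liftable Hecke translate. For the next lemma compare \cite{hain}
and \cite[\S2.2]{chen}.

\begin{lemma}\label{liftable}
If $D^\circ\neq\emptyset$ and $\pi(D)\cap\Hyp$ has codimension at least
two in $\pi(D)$, then $D$ is liftable.
\end{lemma}

\begin{proof}
By \ref{torelli} the period map induces an unramified double cover of
$D^*$. A section of it extends to $D^\circ$, because the period map is
finite and $D^\circ$ is smooth. Since $D$ is simply connected, it
suffices to show that the cover is trivial on a small punctured disc
transversal to a divisor of $D\setminus D^*$ at a general point $y$.

Suppose that it is not. After a cyclic base change we get a family of
stable curves over a disc. Its central fibre has compact type and has
Jacobian $\pi(y)$. A generator of the covering group acts on the family
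over the punctured disc, and changes the sign of the homology basis. By
uniqueness of the stable model the action extends to the central fibre,
and there it is $-1$ on $H^1$. So each component of positive genus has an
automorphism acting as $-1$ on its cohomology, and is hyperelliptic. Thus
$\pi(y)\in\Hyp$, against the hypothesis.
\end{proof}

The next argument goes back to Kra \cite{kra}, see also \cite{moeller}.

\begin{lemma}\label{teich}
If $D$ is liftable, a disc of rank $r\geq2$ in $D$ contains a
decomposable point.
\end{lemma}

\begin{proof}
Otherwise the disc $z\mapsto zX_0$ lifts to Teichm\"uller space. Let $C$
be the curve at $z=0$. By Royden's theorem \cite{royden} the Kobayashi
and Teichm\"uller metrics agree. So the derivative of the lift at $0$ is
represented by a Beltrami differential $\mu$ with
$\|\mu\|_\infty\leq1$. Write $\|\omega\|^2=\int_C|\omega|^2$ for the
Hodge norm. After multiplying $\mu$ by a constant of modulus one, the
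Ahlfors--Rauch formula reads
$X_0(\omega,\omega')=\int_C\mu\,\omega\omega'$.

There are orthonormal forms $\omega_1,\omega_2$ with
$X_0(\omega_i,\omega_i)=1$. This forces $\mu\,\omega_i^2=|\omega_i|^2$
almost everywhere. So the meromorphic function $\omega_1^2/\omega_2^2$ is
real, hence constant. This contradicts the independence of $\omega_1$ and
$\omega_2$.
\end{proof}

\begin{prop}\label{descent}
If $D$ is liftable and $\dim D\geq2$, then $D$ contains a special domain
of codimension one and a special domain of dimension one.
\end{prop}

\begin{proof}
A plane of symmetric forms contains a form of rank at least two. So by
\ref{tangent} $D$ contains a disc of rank at least two. If
$D\setminus D^\circ$ had complex codimension at least two, then by Sard's
theorem almost every translate of this disc under $G(\R)^+$ would lie in
$D^\circ$. This contradicts Lemma \ref{teich}. So $D\setminus D^\circ$
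has a component of codimension one, which is special by \ref{hodge}(1).
Pass to a liftable Hecke translate of it and use induction.
\end{proof}

\begin{teo}[J. Chen {\cite[Thm.~4.1]{chen}}]\label{four}
Let $D$ be liftable of dimension one and rank $r$, with $\pi(D)$ compact.
Then $r\leq4$.
\end{teo}

\begin{proof}
Suppose that $r\geq5$.

\smallskip
\noindent\emph{Step 1: the fibration.} Let $\Gamma\subset G^\der(\QQ)^+$
be a torsion-free arithmetic group contained in the subgroup of level $3$
of $\operatorname{Sp}(2g,\mathbb Z)$. It permutes the two lifts of
$D^\circ$, and we may assume that it fixes them. The moduli space of
curves of compact type with level $3$ structure is fine, and is proper
over the corresponding moduli space of abelian varieties. So
$B=\Gamma\backslash D$ carries a family of stable curves of compact type.
Let $f:Y\to B$ be its minimal regular model. By Lemma \ref{teich} there
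is at least one singular fibre.

By \ref{satake}, after lifting the action of $\Gamma$ on $D$ to
$\operatorname{SL}(2,\R)$, we have
\[
H_\R=(L\otimes W)\oplus H',
\]
see also \cite{viehweg-zuo}. Here $L$ is the uniformizing variation of
rank two, $W$ is an orthogonal local system of rank $r$ and type $(0,0)$,
and $H'_\C$ is a sum of unitary local systems of types $(1,0)$ and
$(0,1)$.

The map $y\mapsto(2g-2)y-K$ extends to a morphism from $Y$ to the
relative Jacobian, which is an abelian scheme. Pull back the
differentials of the flat real coordinates of this scheme and divide by
$2g-2$. This gives a closed $1$-form $\kappa$ on $Y$ with values in
$H_\R^*\cong H_\R$, which induces the identity on the $H^1$ of the
fibres. Its total Hodge type is $(1,1)$.

In flat local frames of $L$ and $W$, symplectic and orthonormal
respectively, the part of $\kappa$ in $L\otimes W$ has components
$dx_i,dy_i$, $1\leq i\leq r$. On the fibres the forms $dx_i+\tau\,dy_i$
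are holomorphic, where $\tau$ is the coordinate of the upper half-plane.

\smallskip
\noindent\emph{Step 2: the nodes.} Each node $e$ divides its fibre into
two sides of positive genus, and gives an orthogonal splitting
$V=V_1\oplus V_2$. Let $X_0$ be as in \ref{tangent} at this point of $D$.
The block of $X_0$ on $V_1\times V_2$ has rank at most one. Indeed, by
the first order plumbing formula \cite[Ch.~III]{fay}, it is a multiple of
the product of the evaluations at the two branches of the corresponding
node of the stable curve. The block is not zero, since otherwise all the
points $zX_0$ would be decomposable.

Choose the frame of $L$ so that $\tau=\sqrt{-1}$ at this point. Then the
forms $\omega_i=dx_i+\sqrt{-1}\,dy_i$ are orthonormal, and
$X_0=\sum\omega_i^*\otimes\omega_i^*$ up to a constant of modulus one.
Let $P_e=P_e'+\sqrt{-1}P_e''$, with $P'_e$ and $P''_e$ real, be the Gram
matrix of their restrictions to one side $Y_e$. The other side has Gram
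matrix $I-P_e$. We choose $Y_e$ so that $s:=\tr P_e\leq r/2$. With
$|\cdot|$ the Hilbert--Schmidt norm, set
\[
b=s-|P_e'|^2+|P_e''|^2,\qquad
\nu=\tr P_e(I-P_e)=s-|P_e'|^2-|P_e''|^2 .
\]
The number $b=\sum_{i,j}(P_e)_{ij}(I-P_e)_{ij}$ is the squared norm of
the block above. So $0<b\leq\min(1,s)$.

The rank of the block is at least $\rank P_e+\rank(I-P_e)-r$. So at most
one eigenvalue of $P_e$ differs from $0$ and $1$. Thus $\nu=s(1-s)$ if
$s\leq1$, and $\nu\leq s-1$ if $s\geq1$. Put
\[
c_e:=3r\Bigl|P_e'-\frac sr I\Bigr|^2-(r+2)|P_e''|^2
=3s(r-s)-(2r+1)b-(r-1)\nu .
\]
If $s\leq1$ we get $c_e\geq(r-4)s^2$. If $1\leq s\leq r/2$ we get
$c_e\geq r-4+(s-1)(2r-2-3s)\geq r-4$. In both cases
\begin{equation}\label{positive}
c_e>0 .
\end{equation}

\noindent\emph{Step 3: two classes.} The form $\kappa\wedge\kappa$ has a
component $\beta$ with values in $\Sym^2W$ and a component $\alpha$ with
values in $\VV=\Sym^2L\otimes\Lambda^2W$:
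\begin{gather*}
\beta_{ij}=\tfrac12(dx_i\wedge dy_j+dx_j\wedge dy_i),\qquad
\alpha^0_{ij}=\tfrac12(dx_i\wedge dy_j-dx_j\wedge dy_i),\\
\alpha^+_{ij}=dx_i\wedge dx_j,\qquad \alpha^-_{ij}=dy_i\wedge dy_j .
\end{gather*}
Set $\theta=\tr\beta$ and $\beta^0=\beta-\theta I/r$. We pair classes
using the flat quadratic forms $\sum_{i,j}\beta_{ij}^2$ on $\Sym^2W$ and
$\sum_{i,j}(\alpha^+_{ij}\alpha^-_{ij}-(\alpha^0_{ij})^2)$ on $\VV$.
Expanding the wedge products gives
\begin{equation}\label{squares}
\alpha\cdot\alpha=-\frac32\int_Y\theta^2,\qquad
\beta^0\cdot\beta^0=-\frac{r+2}{2r}\int_Y\theta^2 .
\end{equation}

Both $\alpha$ and $\beta^0$ have integral zero on a whole fibre. On $Y_e$
the integrals of $\alpha^+$, $\alpha^0$, $\alpha^-$ and $\beta$ are
$P_e''$, $0$, $P_e''$ and $P_e'$. For $\gamma=\alpha$ or $\beta^0$
consider the cohomology class
\[
\tilde\gamma=\gamma+\sum_e\Bigl(\int_{Y_e}\gamma\Bigr)[Y_e].
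\]
We have $Y_e^2=-1$ and $Y_e\cdot Y_{e'}=0$ for $e\neq e'$. So
$\tilde\gamma$ vanishes on every component of every fibre, and
\begin{equation}\label{tilde}
\alpha\cdot\alpha=\tilde\alpha\cdot\tilde\alpha-\sum_e|P_e''|^2,\qquad
\beta^0\cdot\beta^0=\tilde\beta^0\cdot\tilde\beta^0
-\sum_e\Bigl|P_e'-\frac{\tr P_e}rI\Bigr|^2 .
\end{equation}

\noindent\emph{Step 4: Hodge theory.} We use Deligne's Hodge structure on
the cohomology of a compact K\"ahler manifold with coefficients in a
polarized variation \cite[\S2]{zucker}. The class
$\tilde\alpha\in H^2(Y,\VV)$ has type $(2,2)$, since $\alpha$ has this
type and the vectors $\int_{Y_e}\alpha$ have type $(1,1)$.

The system $\VV$ has no invariants, so $H^2(B,\VV)=0$. By the Leray
spectral sequence $\tilde\alpha$ lies in the image of the map
$H^1(B,\VV\otimes H)\to H^2(Y,\VV)$ given by cup product with $\kappa$
and contraction. This map is a morphism of Hodge structures.

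If $T$ is unitary of type $(p,q)$, then by the Eichler--Shimura theorem
$H^1(B,\Sym^kL\otimes T)$ has only the types $(p+k+1,q)$ and $(p,q+k+1)$.
This holds because the Higgs field of $L$ is an isomorphism, see
\cite[\S12]{zucker}. In $\VV\otimes H$ the triple $(k,p,q)$ is $(3,0,0)$,
$(1,1,1)$, $(2,1,0)$ or $(2,0,1)$. So the type $(2,2)$ does not occur,
and $\tilde\alpha=0$.

The class $\tilde\beta^0$ is real of type $(1,1)$, has orthogonal
coefficients, and vanishes on the fibres. The Hodge index theorem with
unitary coefficients gives $\tilde\beta^0\cdot\tilde\beta^0\leq0$. Now
\eqref{squares} and \eqref{tilde} yield $\sum_ec_e\leq0$. Since there is
at least one node, this contradicts \eqref{positive}.
\end{proof}

\section{Simple Jacobians with complex multiplication}\label{sec:proof}

\begin{teo}\label{locus}
If $g$ is admissible, a Hodge locus $S_0\subset\Tg$ of positive dimension
contains no simple abelian variety.
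\end{teo}

\begin{proof}
Suppose that it contains one. We use the notation of \ref{setting}.

\smallskip
\noindent\emph{Step 1: $\dim D\geq2$.} Otherwise the type is (C) with
$n=1$ and one noncompact factor. Then $g=dm$ and $D$ has rank $m$. If
$d=1$, Lemma \ref{rigid} gives $g\leq2$. So $d>1$ and $m$ is even. Since
$2d\mid g$ and $g$ is admissible, $d\geq7$. Then \eqref{xiao} gives
$7m\leq6m+1$, which is false.

\smallskip
\noindent\emph{Step 2: $D$ is a ball and $S$ contains a compact Hodge
locus of dimension one.} By Theorem \ref{nodivisor} and Lemma
\ref{liftable}, $D$ is liftable. By Proposition \ref{descent} and Lemma
\ref{codim}(1), $D$ is the ball of $\su(1,n-1)$, with $n\geq3$, and $S$
contains a Hodge locus of dimension one. If $S$ is compact, this locus is
compact too.

If $S$ is not compact, then $d=1$ and $\lieg$ is the special unitary
algebra of a Hermitian form $\phi$ of signature $(1,n-1)$ over an
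imaginary quadratic field, see \cite[\S1]{moonen}. Fix $v$ with
$\phi(v,v)>0$. As a rational quadratic space, $v^\perp$ is negative
definite of dimension at least four, so it represents every negative
rational number. Choose $w\in v^\perp$ such that the positive number
$-\phi(w,w)/\phi(v,v)$ is not a norm from the field. The plane spanned by
$v$ and $w$ is anisotropic of signature $(1,1)$. It defines the required
compact locus.

\smallskip
\noindent\emph{Step 3: $d=m=1$ and $N=n=g\in\{5,7,11,13\}$.} All the
non-zero tangent vectors of the ball $D$ have the same rank $r$. Apply
Theorem \ref{four} and \eqref{xiao} to a liftable Hecke translate of the
curve found in Step 2. We get $r\leq4$ and $g\leq6r+1$.

A non-zero tangent vector acts on $\C^n$ with rank one, and on
$\Lambda^k\C^n$ with rank $\binom{n-2}{k-1}$. If $t\geq2$, then $n\geq5$,
and a constituent involving the noncompact factor contributes at least
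$n$ to $r$. So $t=1$. Suppose that the noncompact factor acts through
$\Lambda^k\C^n$ with $2\leq k\leq n-2$, so that $n\geq5$. If $2k\neq n$,
this constituent and its dual contribute at least $3$ each. If $2k=n$, it
contributes at least $6$. Hence $N=n$, $r=2m$ and $g=ndm$.

If $m=2$, then $g$ is even, admissible and at most $25$. So $nd$ is $7$
or $11$. Thus $d=1$, $U=0$ and $N$ is odd, which contradicts Lemma
\ref{rigid}. So $m=1$ and $g\leq13$. An admissible $g\leq13$ is prime,
whence $d=1$.

\smallskip
\noindent\emph{Step 4: conclusion.} Now $U=0$, so $S=S_0$. A very general
point of $D$ corresponds to a non-hyperelliptic curve $C$ with simple
Jacobian. Since $H_\C=\C^g\oplus(\C^g)^*$, we have
$H^0(K_C)=V'\oplus V''$ with $\dim V'=1$, and $\liep$ consists of all the
symmetric forms vanishing on $\Sym^2V'$ and on $\Sym^2V''$. By
\ref{torelli}, $\liep$ annihilates $I_2$, so
\[
I_2\subset\Sym^2V'\oplus\Sym^2V'' .
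\]
Let $\rho$ be the involution of $\PP^{g-1}$ induced by $-1$ on $V'$ and
$+1$ on $V''$. It preserves the intersection $\Sigma$ of the quadrics in
$I_2$. By the Enriques--Babbage theorem \cite[III.3]{acgh}, as $g\neq6$,
either $\Sigma=C$ or $C$ is trigonal and $\Sigma$ is a rational normal
scroll of degree $g-2$. The scroll is not a cone, because its Maroni
invariant is at least $(g-4)/3>0$.

If $\Sigma=C$, then $\rho$ is a non-trivial involution of $C$. Since $C$
is not hyperelliptic, the genus of $C/\rho$ lies strictly between $0$ and
$g$. So the Jacobian of $C$ is not simple, a contradiction.

If $\Sigma$ is a scroll, project it from the isolated fixed point of
$\rho$. The image is a non-degenerate surface in $\PP^{g-2}$, so its
degree is at least $g-3$. The projection is constant on the orbits of
$\rho$, so it has degree at least two. Hence $g-2\geq2(g-3)$, that is
$g\leq4$. This is again a contradiction.
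\end{proof}

\begin{teo}\label{coleman}
If $g$ is admissible, there are only finitely many isomorphism classes of
smooth complex curves of genus $g$ whose Jacobian is simple and has
complex multiplication.
\end{teo}

\begin{proof}
By the Torelli theorem, infinitely many such curves would give infinitely
many points of $\Tg$. By \cite{tsimerman} the Zariski closure of a set of
CM points of $\Ag$ is a finite union of Hodge loci. So some Hodge locus
of positive dimension in $\Tg$ would contain a simple abelian variety.
This contradicts Theorem \ref{locus}.
\end{proof}

\begin{remark}\label{sharp}
The families $y^p=x(x-1)(x-\lambda)$ with $p=5$ and $p=7$ give Hodge loci
of dimension one in $\mathsf T_4$ and $\mathsf T_6$, see
\cite{dejong-noot} and \cite[\S4]{fgp}. In both cases $H$ has rank one
over the quaternion division algebra spanned by the monodromy of a
suitable finite cover. So the very general member is simple, and Theorem
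\ref{locus} fails for $g=4$ and $g=6$. For $g=5$ and $g=7$ the Torelli
locus also contains Hodge loci of positive dimension whose general point
is the Jacobian of a smooth curve \cite{moonen-oort}. So in these two
genera simplicity cannot be dropped from Theorem \ref{coleman}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~A. Griffiths and J.~Harris,
\emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{berndt-olmos} J.~Berndt and C.~Olmos, On the index of symmetric
spaces, \emph{J. Reine Angew. Math.} 737 (2018), 33--48.

\bibitem{chai-oort} C.-L. Chai and F.~Oort, Abelian varieties isogenous
to a Jacobian, \emph{Ann. of Math.} 176 (2012), 589--635.

\bibitem{chen} J.~Chen, On the Coleman--Oort conjecture,
arXiv:2612.29287.

\bibitem{clz} K.~Chen, X.~Lu and K.~Zuo, On the Oort conjecture for
Shimura varieties of unitary and orthogonal types, \emph{Compos. Math.}
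152 (2016), 889--917.

\bibitem{coleman} R.~Coleman, Torsion points on curves, in \emph{Galois
representations and arithmetic algebraic geometry}, Adv. Stud. Pure Math.
12, 1987, 235--247.

\bibitem{dejong-noot} A.~J. de Jong and R.~Noot, Jacobians with complex
multiplication, in \emph{Arithmetic algebraic geometry (Texel, 1989)},
Progr. Math. 89, 1991, 177--192.

\bibitem{dejong-zhang} A.~J. de Jong and S.-W. Zhang, Generic abelian
varieties with real multiplication are not Jacobians, in
\emph{Diophantine geometry}, CRM Series 4, Pisa, 2007, 165--172.

\bibitem{deligne-hodge} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ.
Math. IH\'ES} 40 (1971), 5--57.

\bibitem{deligne-shimura} P.~Deligne, Vari\'et\'es de Shimura:
interpr\'etation modulaire, et techniques de construction de mod\`eles
canoniques, Proc. Sympos. Pure Math. 33, Part 2, 1979, 247--289.

\bibitem{fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture
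Notes in Math. 352, Springer, 1973.

\bibitem{fgp} P.~Frediani, A.~Ghigi and G.~P. Pirola, Fujita
decomposition and Hodge loci, \emph{J. Inst. Math. Jussieu} 19 (2020),
1389--1408.

\bibitem{hain} R.~Hain, Locally symmetric families of curves and
Jacobians, in \emph{Moduli of curves and abelian varieties}, Vieweg,
1999, 91--108.

\bibitem{iarrobino-kanev} A.~Iarrobino and V.~Kanev, \emph{Power sums,
Gorenstein algebras, and determinantal loci}, Lecture Notes in Math.
1721, Springer, 1999.

\bibitem{kra} I.~Kra, The Carath\'eodory metric on abelian Teichm\"uller
disks, \emph{J. Analyse Math.} 40 (1981), 129--143.

\bibitem{lu-zuo} X.~Lu and K.~Zuo, The Oort conjecture on Shimura curves
in the Torelli locus of hyperelliptic curves, \emph{J. Math. Pures Appl.}
108 (2017), 532--552.

\bibitem{moeller} M.~M\"oller, Shimura and Teichm\"uller curves,
\emph{J. Mod. Dyn.} 5 (2011), 1--32.

\bibitem{moonen} B.~Moonen, The Coleman--Oort conjecture: reduction to
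three key cases, \emph{Bull. Lond. Math. Soc.} 54 (2022),
arXiv:2201.11971.

\bibitem{moonen-oort} B.~Moonen and F.~Oort, The Torelli locus and
special subvarieties, in \emph{Handbook of moduli, Vol.~II},
International Press, 2013, 549--594.

\bibitem{oort-steenbrink} F.~Oort and J.~Steenbrink, The local Torelli
problem for algebraic curves, in \emph{Journ\'ees de G\'eom\'etrie
Alg\'ebrique d'Angers}, 1980, 157--204.

\bibitem{royden} H.~L. Royden, Automorphisms and isometries of
Teichm\"uller space, in \emph{Advances in the theory of Riemann
surfaces}, Ann. of Math. Stud. 66, 1971, 369--383.

\bibitem{satake} I.~Satake, Holomorphic imbeddings of symmetric domains
into a Siegel space, \emph{Amer. J. Math.} 87 (1965), 425--461.

\bibitem{tsimerman} J.~Tsimerman, The Andr\'e--Oort conjecture for
$\mathcal A_g$, \emph{Ann. of Math.} 187 (2018), 379--390.

\bibitem{viehweg-zuo} E.~Viehweg and K.~Zuo, A characterization of
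certain Shimura curves in the moduli stack of abelian varieties,
\emph{J. Differential Geom.} 66 (2004), 233--287.

\bibitem{zucker} S.~Zucker, Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric, \emph{Ann. of Math.} 109
(1979), 415--476.

\end{thebibliography}

\end{document}
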